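\documentclass[12pt, leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\CS}{CS}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Strong approximation for zero-cycles]{Strong approximation for zero-cycles on homogeneous spaces with finite stabilizers}
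\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On homogeneous spaces of $\SL_n$ with finite nonabelian stabilizers, the Brauer--Manin obstruction is known to be insufficient for integral points.
We prove that it is sufficient for integral zero-cycles, for every finite stabilizer, every number field and every integral model.
As a consequence, an embedding problem with restricted ramification whose local solutions satisfy reciprocity can be solved over extensions of coprime degrees, without any further ramification.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field and let $X$ be a homogeneous space of $\SL_n$ over $k$ ($n \geq 2$) with finite geometric stabilizers.
We do not assume that $X$ has a rational point.
We study the integral points of $X$ over finite extensions of $k$, and we ask how far they are governed by the Brauer group $\Br(X)$.

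\subsection{Review of the known cases}

For connected stabilizers, and for finite abelian ones, the Brauer--Manin obstruction accounts for the failure of strong approximation and of the integral Hasse principle.
This is due to Colliot-Th\'el\`ene and Xu \cite{CTX} and to Borovoi and Demarche \cite{BD}.

Demarche \cite[Th\'eor\`eme 2.1]{Dem} showed that this is false for $\SL_n/H$ whenever $H$ is a nonabelian $p$-group and $k$ contains enough roots of unity.
Using a result of Liu and Xu \cite{LX}, he also obtained a model over $\Z$ of $\SL_4/Q_8$ that has no integral point and no integral Brauer--Manin obstruction \cite[\S 4]{Dem}.
To explain such examples one has to pass to \'etale coverings, see \cite{De1}.

If integrality is not required, much is known.
Harpaz and Wittenberg \cite[Th\'eor\`eme A]{HW} proved Conjecture (E) of Colliot-Th\'el\`ene, Sansuc, Kato and Saito on zero-cycles for smooth compactifications of all homogeneous spaces of linear groups; a recent refinement is \cite{LW}.
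Weak approximation for rational points, up to the Brauer--Manin obstruction, holds for supersolvable stabilizers \cite[Th\'eor\`eme B]{HW} and even for solvable ones \cite{De2}.
None of these results gives integrality at all places outside a prescribed finite set.

\subsection{Aim of this paper}

These two lines of work leave the following question, which is the integral form of Conjecture (E) for $X$.
Does the failure found by Demarche persist for zero-cycles?
We show that it does not.

Let $S$ be a finite set of places of $k$ containing the archimedean ones, and let $\cO_{k,S}$ be the ring of $S$-integers.
A \emph{model} of $X$ is a separated, faithfully flat $\cO_{k,S}$-scheme $\cX$ of finite type with generic fibre $X$.
A zero-cycle on $X$ is \emph{integral} if every closed point in its support extends to a point of $\cX(\cO_{K,S})$, where $K$ is the residue field.
Integral zero-cycles on $X_v = X \otimes_k k_v$ are defined in the same way for $v \notin S$.

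We write $z \sim z'$ if two zero-cycles have the same class in Suslin homology, that is, if $z - z'$ is the difference of the fibres at $0$ and $1$ of a finite correspondence from $\mathbb{A}^1$.
This is the usual substitute for rational equivalence on a non-proper variety.
Finally, $\langle \beta, z_v \rangle \in \Q/\Z$ denotes the local Brauer--Manin pairing.

\begin{thm}\label{thm:main}
Let $\cX$ be any model of $X$ over $\cO_{k,S}$ and let $d \in \Z$.
For every place $v$ of $k$, let $z_v$ be a zero-cycle of degree $d$ on $X_v$, integral if $v \notin S$.
Suppose that
\[
\sum_v \langle \beta, z_v \rangle = 0 \quad \text{for all } \beta \in \Br(X).
\]
Then, for every finite set $T$ of places, there is an integral zero-cycle $z$ of degree $d$ on $X$ such that $z \sim z_v$ on $X_v$ for all $v \in T$.
\end{thm}

The set $T$ may contain all of $S$, so no place is left out.
By the reciprocity law, the hypothesis holds for the localizations of any integral zero-cycle of degree $d$.
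Taking $d = 1$, we obtain in particular:

\begin{cor}\label{cor:index}
If there is no integral Brauer--Manin obstruction on $\cX$, then $\cX$ has $S$-integral points over finitely many extensions of $k$ whose degrees have greatest common divisor $1$.
\end{cor}

For instance, the above model of $\SL_4/Q_8$ has an integral point over some number field of odd degree.
We obtain no bound for the degrees, and we do not treat ambient groups other than $\SL_n$.

\subsection{Embedding problems with restricted ramification}

There is also a purely Galois-theoretic version.
Let $G_{k,S}$ be the Galois group of the maximal extension of $k$ unramified outside $S$.

\begin{thm}\label{thm:emb}
Let $1 \to N \to E \to G_{k,S} \to 1$ be an extension of profinite groups with $N$ finite, and assume that $S$ contains the places dividing $\# N$.
For $v \in S$, let $\psi_v \colon G_{k_v} \to E$ be a lift of $G_{k_v} \to G_{k,S}$.
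Suppose that
\[
\sum_{v \in S} \inv_v(\psi_v^* \beta) = 0 \quad \text{for all primes } \ell \mid \# N \text{ and all } \beta \in H^2(E, \mu_{\ell^\infty}).
\]
Then there are finite extensions $K_1, \dots, K_r$ of $k$, with degrees of greatest common divisor $1$, such that each map $G_{K_i,S} \to G_{k,S}$ lifts to $E$.
\end{thm}

The group $N$ need not be solvable, and the solutions ramify at no place outside $S$.

\subsection{Method of proof}

In \S \ref{sec:prelim} and \S \ref{sec:scholz} we solve embedding problems whose kernel is an $\ell$-group, with prescribed local behaviour, allowing additional ramification only at primes of a very special kind.
These primes go back to Scholz and Reichardt (see \cite[Chapter 2]{Ser}).
When the base field contains $\mu_\ell$, their induction meets an obstruction, which Shafarevich removed by his shrinking process (see \cite[Chapter IX, \S 6]{NSW}).
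We instead identify it with an arithmetic Chern--Simons invariant in the sense of \cite{Kim, CKKPY}, and we prescribe these invariants one step in advance.
Keeping track of such a class in degree three, called an orientation, is an idea that also occurs in the work of Sawin and Wood on $3$-manifolds \cite{SW}.

In \S \ref{sec:cycles} we pass to zero-cycles and cancel the additional primes.
The reduction to Sylow subgroups follows \cite{HW}, and turning local zero-cycles into local points over an extension of $k$ follows \cite{Lia}.
The combination of Krasner's lemma, to prescribe the completions of a larger base field, with an induction that twists lifts by Grunwald--Wang characters is used by Greither and Kataoka \cite[\S 5]{GK}.
They avoid the lifting obstruction by working in cohomological dimension one, and they do not control the other ramified primes.

In \S \ref{sec:move} we prove a moving lemma that makes the resulting cycle integral; it builds on the method of Moret-Bailly \cite{MB}.
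The theorems are deduced in \S \ref{sec:proofs}.
The main results of \cite{HW} and \cite{De2} are not used.

\section{Cohomological preliminaries}\label{sec:prelim}

In this section and the next, $\ell$ is a prime number and $K$ is a number field containing $\mu_\ell$.
We put $\mu = \mu_{\ell^\infty}$ and write this module additively.
All cochains and homomorphisms are continuous.
For each place $w$ of $K$ we write $G_w = G_{K_w}$, and we fix an embedding $\iota_w \colon G_w \to G_K$.
A finite place $w$ has \emph{degree one} if $K_w = \Q_p$ for some $p$.
These places have density one, so they are available in every application of Chebotarev's theorem.

\subsection{Duality}

Let $T$ be a finite set of places containing those above $\ell$ and $\infty$.
We use two facts from \cite[(8.6.10)]{NSW}.
First, the images of $H^1(G_{K,T}, \Z/\ell)$ and $H^1(G_{K,T}, \mu_\ell)$ in the sums of the local groups over $T$ are exact annihilators of each other.
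Second, $H^3(G_{K,T}, \mu)$ is a sum of copies of $H^3(\R, \mu)$.
The latter group vanishes because $\mu$ is divisible, so
\begin{equation}\label{eq:H3}
H^3(G_{K,T}, \mu) = 0, \qquad H^3(G_K, \mu) = 0.
\end{equation}

Let $M_T$ be the maximal abelian extension of $K$ of exponent $\ell$ unramified outside $T$.
The following lemma is standard.

\begin{lem}\label{lem:PT}
The following hold.
\begin{itemize}
\item[(1)]
Let $Q$ be a finite set of places outside $T$, and let $\delta_w \in \Hom(G_w, \Z/\ell)$ for $w \in T$.
Suppose that $\sum_{w \in T} \inv_w(\delta_w \cup \theta) = 0$ for every $\theta \in \Hom(G_{K,T}, \mu_\ell)$ that is locally trivial at $Q$.
Then there is $a \in \Hom(G_{K, T \cup Q}, \Z/\ell)$ with $a \iota_w = \delta_w$ for all $w \in T$.
\item[(2)]
If $w \notin T$ splits completely in $M_T$, there is $a \in \Hom(G_{K, T \cup \{w\}}, \Z/\ell)$ that is ramified at $w$ and locally trivial at $T$.
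\end{itemize}
\end{lem}

\begin{proof}
(1) The functional $\theta \mapsto \sum_{w \in T} \inv_w(\delta_w \cup \theta)$ on $H^1(G_{K, T \cup Q}, \mu_\ell)$ vanishes on the kernel of restriction to $Q$.
By local duality it equals $-\sum_{w \in Q} \inv_w(\delta_w \cup \theta)$ for suitable $\delta_w$, $w \in Q$.
Now apply global duality for $T \cup Q$.

(2) The image of $H^1(G_{K, T \cup \{w\}}, \mu_\ell)$ in $H^1(G_w, \mu_\ell)$ contains no nonzero unramified class.
Hence its annihilator contains a ramified character $\delta_w$.
Apply global duality to $\delta_w$ and the zero characters at $T$.
\end{proof}

\subsection{Orientations}\label{ss:setting}

We fix the following data.
\begin{itemize}
\item
A finite set $\Sigma$ of places of $K$ containing those above $\ell$ and $\infty$.
\item
A surjection $\varphi \colon G_K \to \Gamma$, unramified outside $\Sigma$, whose kernel acts trivially on $\mu$, and such that $H^3(\Gamma, \mu) = 0$.
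\item
An extension $1 \to N \to E \overset{\pi}{\to} \Gamma \to 1$ of profinite groups, where $N$ is a finite $\ell$-group on which $E$ acts through an $\ell$-group.
\item
An open normal subgroup $V_0 \subset \Gamma$ and a homomorphic section $s \colon V_0 \to E$ with normal image. This image centralizes $N$.
\item
Homomorphisms $\psi_w \colon G_w \to E$ with $\pi \psi_w = \varphi \iota_w$, for $w \in \Sigma$.
\end{itemize}

A \emph{relative cocycle} is a pair $(c, (t_w)_{w \in \Sigma})$ with $c \in Z^3(E, \mu)$, $t_w \in C^2(G_w, \mu)$ and $dt_w = \psi_w^* c$.
Let $H^3(E, \Sigma)$ be the group of relative cocycles modulo those of the form $(df, (\psi_w^* f + dg_w))$.
It is a torsion group, and we have an exact sequence
\begin{equation}\label{eq:rel}
H^2(E, \mu) \to \bigoplus_{w \in \Sigma} H^2(G_w, \mu) \to H^3(E, \Sigma) \to H^3(E, \mu).
\end{equation}

\begin{defn}
An \emph{orientation} is a homomorphism $y \colon H^3(E, \Sigma) \to \Q/\Z$ such that $y(0, (t_w)) = \sum_{w \in \Sigma} \inv_w(t_w)$ for all families of $2$-cocycles $t_w$.
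\end{defn}

By \eqref{eq:rel} and the injectivity of $\Q/\Z$, an orientation exists if and only if
\begin{equation}\label{eq:rec}
\sum_{w \in \Sigma} \inv_w(\psi_w^* \beta) = 0 \quad \text{for all } \beta \in H^2(E, \mu).
\end{equation}

\subsection{Scholz solutions and their invariants}

A \emph{level} is a pair $(V, m)$, where $m$ is a power of $\ell$ divisible by $\ell \cdot \# N$, and $V \subset V_0$ is an open normal subgroup of $\Gamma$ acting trivially on $\mu_m$.
A level $(V', m')$ is \emph{deeper} if $V' \subset V$ and $m \mid m'$.

\begin{defn}\label{defn:scholz}
A \emph{Scholz solution} of level $(V, m)$ consists of a homomorphism $\psi \colon G_K \to E$ with $\pi \psi = \varphi$, a finite set $Q$ of places of degree one outside $\Sigma$, and elements $\tau_w \in N$ and $\alpha_w \in \Hom(G_w, \Z/m)$ for $w \in Q$, subject to the following conditions.
\begin{itemize}
\item[(S1)]
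For $w \in \Sigma$ we have $\psi \iota_w = \psi_w$.
Here $\iota_w$ may be replaced by a conjugate under $\ker \varphi$, and this choice is part of the data.
\item[(S2)]
$\psi$ is unramified outside $\Sigma \cup Q$.
\item[(S3)]
For $w \in Q$ we have $\varphi \iota_w(G_w) \subset V$ and $\psi \iota_w(g) = s(\varphi \iota_w(g))\, \tau_w^{\alpha_w(g)}$.
\end{itemize}
\end{defn}

Note that $\alpha_w$ carries more information than $\psi$ does; we will exploit this.
By reducing the $\alpha_w$ modulo $m$, a solution of a deeper level becomes one of level $(V, m)$.

We say that a cochain on $E$ (resp.\ on $\Z_\ell$) is \emph{visible} at level $(V, m)$ if it factors through $E/s(V)$ (resp.\ $\Z/m$) and has values in $\mu_m$.
Here $\Z_\ell$ acts trivially on $\mu$.
Any finite collection of cochains is visible at all sufficiently deep levels.

Let $\lambda \in H^3(E, \Sigma)$.
We view each $\tau \in N$ as the homomorphism $\Z_\ell \to E$, $i \mapsto \tau^i$.
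A \emph{representative} of $\lambda$ consists of a relative cocycle $(c, (t_w))$ in this class and cochains $b_\tau \in C^2(\Z_\ell, \mu)$ with $db_\tau = \tau^* c$, for $\tau \in N$.
These exist since $\Z_\ell$ has cohomological dimension one.

Let $\psi$ be a Scholz solution of a level at which $c$ and the $b_\tau$ are visible.
We extend the family $(t_w)$ to all places so that $dt_w = (\psi \iota_w)^* c$.
For $w \in Q$ we put $t_w = \alpha_w^* b_{\tau_w}$.
For $w \notin \Sigma \cup Q$ we take $t_w$ to be inflated from the unramified quotient $\hat{\Z}$ of $G_w$, which determines it up to a coboundary.
By \eqref{eq:H3} there is $B \in C^2(G_K, \mu)$ with $dB = \psi^* c$.
We define
\begin{equation}\label{eq:CS}
\CS_\psi(\lambda) = \sum_w \inv_w(t_w - \iota_w^* B) \in \Q/\Z.
\end{equation}
Almost all terms vanish because $B$ is unramified almost everywhere.
By the reciprocity law the sum does not depend on $B$.

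\begin{lem}\label{lem:CS}
Let $\Lambda \subset H^3(E, \Sigma)$ be a finite subgroup, and choose a representative for each of its elements.
At all sufficiently deep levels, $\CS_\psi \colon \Lambda \to \Q/\Z$ is a homomorphism for every Scholz solution $\psi$.
Two systems of representatives give the same map at all sufficiently deep levels.
\end{lem}

\begin{proof}
Formula \eqref{eq:CS} is additive in the representative, so it suffices to compare two representatives of one class.
Write $c' = c + df$ and $t'_w = t_w + \psi_w^* f + dg_w$ for $w \in \Sigma$.
The cocycle $b'_\tau - b_\tau - \tau^* f$ on $\Z_\ell$ is a coboundary $dh_\tau$.
If $f$ and the $h_\tau$ are visible too, then $t'_w - t_w - (\psi \iota_w)^* f$ is a coboundary for every $w$.
We conclude by taking $B' = B + \psi^* f$.
\end{proof}

\section{Construction of Scholz solutions}\label{sec:scholz}

We keep the data of \S \ref{ss:setting}.
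The goal of this section is the following theorem.
Later we only need the case $\Lambda = 0$, but the induction requires the general statement.

\begin{thm}\label{thm:scholz}
Let $y$ be an orientation and $\Lambda \subset H^3(E, \Sigma)$ a finite subgroup.
At every sufficiently deep level there is a surjective Scholz solution $\psi$ with $\CS_\psi = y$ on $\Lambda$.
In particular, \eqref{eq:rec} implies that Scholz solutions exist at every level.
\end{thm}

We argue by induction on $\# N$.
If $N = 1$, take $\psi = \varphi$ and $Q = \emptyset$.
Since $H^3(\Gamma, \mu) = 0$, every class has a representative with $c = 0$, and then \eqref{eq:CS} is the formula defining an orientation.

Let $N \neq 1$.
As $E$ acts on $N$ through an $\ell$-group, $N$ contains a subgroup $N_0 = \langle \nu \rangle$ of order $\ell$ that is central in $E$.
Put $\ol{E} = E/N_0$; a bar denotes the induced data for $\ol{E}$.
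Composing $y$ with inflation gives an orientation $\ol{y}$ for $\ol{E}$.

\subsection{Choice of representatives}\label{ss:reps}

We use the spectral sequence of $N_0 \subset E$ in the form of \cite[Chapter II]{HS}.
It comes from the filtration of normalized cochains whose $j$-th step consists of those for which the last $j$ arguments matter only modulo $N_0$.

Let $\Lambda_2 \subset \Lambda$ be the subgroup of classes for which $c$ restricts to zero in $H^3(N_0, \mu)$.
Since $\mu$ is divisible, we have $H^2(N_0, \mu) = 0$.
Hence each $\lambda \in \Lambda_2$ can be represented with a normalized cocycle $c(x, x', x'')$ that depends on $x'$ and $x''$ only modulo $N_0$.
Put $u_\lambda(x', x'') = c(\nu, x', x'')$.
The cocycle identity shows that $u_\lambda$ is a normalized element of $Z^2(\ol{E}, \mu_\ell)$ and that
\begin{equation}\label{eq:u}
c(\nu^i x, x', x'') = c(x, x', x'') + i\, u_\lambda(x', x'').
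\end{equation}
The class of $u_\lambda$ is the image of $c$ in $E_\infty^{2,1}$, which is a subgroup of $H^2(\ol{E}, \mu_\ell)$ because $E_2^{0,2} = 0$.
So $\lambda \mapsto [u_\lambda]$ is a homomorphism on $\Lambda_2$, and its kernel $\Lambda_0$ consists of classes inflated from $H^3(\ol{E}, \Sigma)$.
Let
\[
\Lambda_1 = \{ \lambda \in \Lambda_2 : \inv_w(\ol{\psi}_w^{\,*} u_\lambda) = 0 \text{ for all } w \in \Sigma \}.
\]
We thus have $\Lambda_0 \subset \Lambda_1 \subset \Lambda_2 \subset \Lambda$, and we fix representatives as follows.
\begin{itemize}
\item
For $\lambda \in \Lambda_0$, we inflate a representative of a class $\ol{\lambda} \in H^3(\ol{E}, \Sigma)$, with $\ol{c}$ normalized and $\ol{b}_1 = 0$.
Then $u_\lambda = 0$.
\item
For the other $\lambda \in \Lambda_2$, we take $c$ as above, and $b_\tau = 0$ for $\tau \in N_0$.
\item
For $\lambda \notin \Lambda_2$, we arrange that $c(\nu^i, \nu^j, \nu^h) = i \lfloor (j+h)/\ell \rfloor \zeta_\lambda$ for $0 \leq i, j, h < \ell$, with $0 \neq \zeta_\lambda \in \mu_\ell$.
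This is possible since these cocycles represent the nonzero classes in $H^3(N_0, \mu)$.
Let $\epsilon_0, \epsilon_1 \colon \Z_\ell \to \Z/\ell$ be the first two $\ell$-adic digits.
As $-d\epsilon_1$ is the carry from the first digit, we may take $b_\nu = (\epsilon_0 \cup \epsilon_1) \zeta_\lambda$.
\end{itemize}

Let $(V, m)$ be any level that is deep enough for Lemma \ref{lem:CS} with these choices.
We also require that, for $\lambda \in \Lambda_2$ and $\tau \in N$, the cocycle $\tau^* u_\lambda \in Z^2(\Z_\ell, \mu_\ell)$ is the coboundary of a visible cochain with values in $\mu_\ell$.
We will construct the desired solution at this level.

\subsection{Lifting}\label{ss:lift}

Put $\ol{G} = \ol{E}/\ol{s}(V)$.
Choose a function $\eta \colon E/s(V_0) \to \Z/\ell$ with $\eta(\nu x) = \eta(x) + 1$; then $d\eta$ is inflated from $\ol{G}$.
For each $\ol{\tau} \in N/N_0$ choose a lift $\tau \in N$.
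For $\theta \in \Hom(\ol{G}, \mu_\ell)$, let $\ol{\lambda}_\theta \in H^3(\ol{E}, \Sigma)$ be the class with representative
\[
c = d\eta \cup \theta, \qquad t_w = \psi_w^*(\eta \cup \theta), \qquad b_{\ol{\tau}} = \tau^*(\eta \cup \theta).
\]
Its inflation to $E$ is trivial, so $\ol{y}(\ol{\lambda}_\theta) = 0$.

Apply the induction hypothesis to the group generated by the $\ol{\lambda}_\theta$ and by the $\ol{\lambda}$ with $\lambda \in \Lambda_0$.
By Lemma \ref{lem:CS}, we obtain a surjective Scholz solution $\ol{\psi}$, with set of places $\ol{Q}$, such that
\begin{equation}\label{eq:ind}
\CS_{\ol{\psi}}(\ol{\lambda}_\theta) = 0, \qquad \CS_{\ol{\psi}}(\ol{\lambda}) = y(\lambda) \quad (\lambda \in \Lambda_0)
\end{equation}
for the chosen representatives.
Its level is deeper than $(V, m)$, but we regard it as a solution of level $(V, m)$.
This does not affect \eqref{eq:ind}, since these representatives are visible at $(V, m)$.
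Let $L/K$ be the $\ol{G}$-extension defined by $\ol{\psi}$; it contains $\mu_m$.

We say that a Scholz solution $\psi$ for $E$ \emph{lies over} $\ol{\psi}$ if the following hold.
It lifts $\ol{\psi}$, with the same embeddings, and $Q \supset \ol{Q}$.
At $w \in \ol{Q}$ it has the same $\alpha_w$, and $\tau_w$ is the chosen lift of $\ol{\tau}_w$.
At $w \in Q \setminus \ol{Q}$ it has $\tau_w = \nu$.
Such a solution satisfies $\CS_\psi = y$ on $\Lambda_0$ by \eqref{eq:ind}.
Indeed, the two sums \eqref{eq:CS} agree term by term, since we can take $t_w = 0$ in both for $w \in Q \setminus \ol{Q}$.

We will use the following observation several times.
Let $\psi$ be any lift of $\ol{\psi}$, and let $w \notin \Sigma \cup \ol{Q}$ be a place of degree one that splits completely in $L$.
Then $\psi \iota_w$ and $s \varphi \iota_w$ differ by a character $G_w \to N_0$.
As $\mu_m \subset K_w$, this character lifts to $\Z/m$.
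Hence (S3) holds at $w$, with $\tau_w = \nu$ and a suitable $\alpha_w$.

\begin{prop}\label{prop:lift}
There is a surjective Scholz solution $\psi$ lying over $\ol{\psi}$, with a place $w_0 \in Q \setminus \ol{Q}$ at which $\alpha_{w_0} \bmod \ell$ is ramified.
\end{prop}

\begin{proof}
At every place $w$ we have a lift $\psi_w$ of $\ol{\psi} \iota_w$ to $E$.
It is given for $w \in \Sigma$; for $w \in \ol{Q}$ we define it by the formula in (S3); elsewhere we choose an unramified lift.
Since $H^2(G_K, \Z/\ell) \simeq \Br(K)[\ell]$ satisfies the Hasse principle, there is a global lift $\psi^0$ of $\ol{\psi}$.
Let $T \supset \Sigma \cup \ol{Q}$ be a finite set outside which $\psi^0$ is unramified.
For $w \in T$ write $\psi_w = \nu^{\delta_w} \cdot \psi^0 \iota_w$ with $\delta_w \in \Hom(G_w, \Z/\ell)$.

We compute $\CS_{\ol{\psi}}(\ol{\lambda}_\theta)$ with $B = (\psi^0)^*(\eta \cup \theta)$.
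We may take $t_w = \psi_w^*(\eta \cup \theta)$ for all $w \in T$, and $t_w = \iota_w^* B$ for $w \notin T$.
Therefore \eqref{eq:ind} reads
\[
\sum_{w \in T} \inv_w(\delta_w \cup \theta) = 0 \quad \text{for all } \theta \in \Hom(\Gal(L/K), \mu_\ell).
\]
Choose a finite set $Q'$ of places of degree one outside $T$ that split completely in $L$ and whose Frobenius elements generate $\Gal(L M_T/L)$.
A character $G_{K,T} \to \mu_\ell$ that is locally trivial at $Q'$ factors through $\Gal(L/K)$.
So Lemma \ref{lem:PT}(1) gives a character $a$ such that $\nu^a \psi^0$ restricts to $\psi_w$ for $w \in T$ and is unramified outside $T \cup Q'$.
By the observation above, this is a Scholz solution lying over $\ol{\psi}$.

Finally, enlarge $T$ to contain $Q'$, and take a place $w_0 \notin T$ of degree one that splits completely in $L M_T$.
Twist once more, by the character of Lemma \ref{lem:PT}(2).
The inertia group at $w_0$ now maps onto $N_0$.
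Since $\ol{\psi}$ is surjective, so is the new solution.
\end{proof}

\subsection{Correcting the invariant}

The solution of Proposition \ref{prop:lift} has the right invariant on $\Lambda_0$.
The next three lemmas correct it successively on $\Lambda_1$, $\Lambda_2$ and $\Lambda$, which will complete the proof of Theorem \ref{thm:scholz}.
Each modification preserves surjectivity and the property of $w_0$.

\begin{lem}
By twisting $\psi$ with a character, we can add any element of $\Hom(\Lambda_1/\Lambda_0, \Q/\Z)$ to $\CS_\psi|_{\Lambda_1}$.
\end{lem}

\begin{proof}
For $\lambda \in \Lambda_1$, the class of $\ol{\psi}^{\,*} u_\lambda$ is everywhere locally trivial.
This holds at $\Sigma$ by the definition of $\Lambda_1$, at $\ol{Q}$ by the choice of the level, and elsewhere because it is unramified.
Hence $\ol{\psi}^{\,*} u_\lambda = d\rho_\lambda$ with $\rho_\lambda \in C^1(G_K, \mu_\ell)$; we take $\rho_\lambda = 0$ for $\lambda \in \Lambda_0$.
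Let $T \supset \Sigma \cup Q$ be a finite set such that all $\rho_\lambda$ factor through $G_{K,T}$.

Since $u_\lambda$ is normalized and factors through $\ol{G}$, we have $\rho_\lambda(gh) = \rho_\lambda(g) + \rho_\lambda(h)$ whenever $g$ or $h$ lies in $G_L$.
Thus $\rho_\lambda|_{G_L}$ is a homomorphism invariant under conjugation by $G_K$.

Let $\lambda \notin \Lambda_0$.
We claim that $\rho_\lambda$ does not vanish on $G_{L M_T}$.
Otherwise $\rho_\lambda|_{G_L}$ would factor through the subgroup $\Gal(L M_T/L)$ of $\Gal(M_T/K)$, and would extend to a character $\chi \colon G_K \to \mu_\ell$.
Then $\rho_\lambda - \chi$ would factor through $\ol{G}$, so $u_\lambda$ would be a coboundary, a contradiction.

By Chebotarev's theorem there are distinct places $w_\lambda \notin T$ of degree one, for $\lambda \in \Lambda_1 \setminus \Lambda_0$, such that $w_\lambda$ splits completely in $L M_T$ and $\rho_\lambda \iota_{w_\lambda} \neq 0$.
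Let $Q'$ be the set of these places.
Let $a_\lambda$ be the character that Lemma \ref{lem:PT}(2) attaches to $w_\lambda$, and let $A$ be the group generated by the $a_\lambda$.
For $a \in A$, the twist $\psi' = \nu^a \psi$ is a Scholz solution lying over $\ol{\psi}$, with set of places $Q \cup Q'$.

Let $\lambda \in \Lambda_1$.
By \eqref{eq:u} we have $\psi'^* c = \psi^* c - d(a \cup \rho_\lambda)$, so we can take $B' = B - a \cup \rho_\lambda$.
The local cochains compare as follows.
\begin{itemize}
\item
For $w \in T$ we have $a \iota_w = 0$ and $t'_w = t_w$.
\item
For $w \in Q'$ both pull-backs of $c$ vanish identically, and $t'_w = t_w = 0$.
\item
For all other $w$ we can take $t'_w = t_w - \iota_w^*(a \cup \rho_\lambda)$, which is unramified.
\end{itemize}
It follows that
\[
\CS_{\psi'}(\lambda) - \CS_\psi(\lambda) = \sum_{w \in Q'} \inv_w(a \iota_w \cup \rho_\lambda \iota_w).
\]
This is additive in $a$ and vanishes for $\lambda \in \Lambda_0$, so it defines a homomorphism $A \to \Hom(\Lambda_1/\Lambda_0, \Q/\Z)$.
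For $\lambda \notin \Lambda_0$ and $a = a_\lambda$, only $w_\lambda$ contributes.
Its contribution is nonzero, being the pairing of a ramified character with a nonzero unramified one.
So no nonzero element of $\Lambda_1/\Lambda_0$ is killed by the image of $A$, and the homomorphism is surjective.
\end{proof}

\begin{lem}
By changing the embeddings $\iota_w$ for $w \in \Sigma$, we can add any element of $\Hom(\Lambda_2/\Lambda_1, \Q/\Z)$ to $\CS_\psi|_{\Lambda_2}$.
\end{lem}

\begin{proof}
Choose $g \in G_K$ with $\psi(g) = \nu$; note that $g \in \ker \varphi$.
Fix $w \in \Sigma$ and replace $\iota_w$ by $\iota'_w = g^{-1} \iota_w g$.
Since $\nu$ is central, (S1) still holds.
The standard homotopy between conjugation by $g$ and the identity shows that $\iota'^{\,*}_w B - \iota_w^* B$ is, up to a coboundary, the pull-back by $\psi_w$ of
\[
(x, x') \mapsto c(\nu, x, x') - c(x, \nu, x') + c(x, x', \nu).
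\]
For $\lambda \in \Lambda_2$ this cochain is $u_\lambda$.
So $\CS_\psi(\lambda)$ changes by $-\inv_w(\ol{\psi}_w^{\,*} u_\lambda)$.
The operation can be repeated, and by the definition of $\Lambda_1$ these characters generate $\Hom(\Lambda_2/\Lambda_1, \Q/\Z)$ as $w$ runs over $\Sigma$.
\end{proof}

\begin{lem}
By changing $\alpha_{w_0}$, we can add any element of $\Hom(\Lambda/\Lambda_2, \Q/\Z)$ to $\CS_\psi$.
\end{lem}

\begin{proof}
Let $\chi \colon G_{w_0} \to \Z/m$ be an unramified surjection, and replace $\alpha_{w_0}$ by $\alpha_{w_0} + \ell \chi$.
Condition (S3) still holds since $\nu^\ell = 1$, and only $t_{w_0} = \alpha_{w_0}^* b_\nu$ is affected.
For $\lambda \in \Lambda_2$ we have $b_\nu = 0$, so nothing changes.
For $\lambda \notin \Lambda_2$, the digit $\epsilon_1 \circ \alpha_{w_0}$ increases by $\chi \bmod \ell$, so $t_{w_0}$ increases by $(\alpha_{w_0} \cup \chi) \zeta_\lambda$.
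This has nonzero invariant because $\alpha_{w_0} \bmod \ell$ is ramified.
Since $\Lambda/\Lambda_2$ has order at most $\ell$, repeating the operation gives all its characters.
\end{proof}

\section{From Scholz solutions to zero-cycles}\label{sec:cycles}

We return to the homogeneous space $X$.
In this section we construct a global zero-cycle with the right local behaviour, up to an equivalence relation that is finer than $\sim$.

\subsection{Points and solutions}\label{ss:points}

Fix $x_* \in X(\ol{k})$, with stabilizer $N$, and put
\[
\Pi = \{ (g, \sigma) \in \SL_n(\ol{k}) \rtimes G_k : g \cdot \sigma(x_*) = x_* \}.
\]
This is an extension of $G_k$ by $N$.
Only finitely many matrices $g$ occur in it.
Let $k_0/k$ be a finite, totally imaginary Galois extension containing $\mu_{\# N}$, over which $x_*$ and all these matrices are defined.
Then $U = \{ (1, \sigma) : \sigma \in G_{k_0} \}$ is normal in $\Pi$.
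The map
\[
Y = \SL_{n, k_0} \to X, \qquad h \mapsto h x_*,
\]
is an \'etale Galois covering with group $\Delta = \Pi/U$.

We call a finite set $S$ of places \emph{admissible} if it contains the archimedean places, those dividing $\# N$, and those ramified in $k_0$.
For such an $S$, dividing $\Pi$ by the copy of $\ker(G_k \to G_{k,S})$ in $U$ gives an extension
\[
1 \to N \to E \to G_{k,S} \to 1,
\]
with the section $s(\sigma) = (1, \sigma)$ over $V_0 = G_{k_0, S}$.

Let $F \supset k$ be a field.
A point $P = h x_* \in X(F)$, with $h \in \SL_n(\ol{F})$, defines a lift $\psi_P \colon G_F \to E$ of $G_F \to G_{k,S}$ by $\sigma \mapsto (h^{-1} \sigma(h), \sigma)$.
Since $H^1(F, \SL_n)$ is trivial, this gives a bijection between the $\SL_n(F)$-orbits in $X(F)$ and the $N$-conjugacy classes of such lifts.
If $F$ is a local field, the orbits are open.
A class $\beta \in H^2(E, \mu_{\ell^\infty})$, with $\ell \mid \# N$, defines an element of $\Br(X)$ whose value at $P$ is $\psi_P^* \beta$.

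For a finite \'etale $F$-algebra $L$ and $P \in X(L)$, let $[P]_{L/F}$ be the push-forward of $P$, a zero-cycle on $X_F$ of degree $[L:F]$.
We write $z \approx z'$ if $z - z'$ is a sum of cycles of the form
\[
[gP]_{L/F} - [P]_{L/F}, \qquad P \in X(L), \ g \in \SL_n(L).
\]
As $\SL_n(L)$ is generated by elementary matrices, $z \approx z'$ implies $z \sim z'$.
Over $k_v$, the relation $\approx$ preserves the pairing with the classes $\beta$ above.

Let $v \notin S$ and let $L/k_v$ be a finite extension.
We call $P \in X(L)$ \emph{unramified} if $\psi_P$ is unramified.
A zero-cycle on $X_v$ is \emph{unramified} if it is a $\Z$-linear combination of cycles $[P]_{L/k_v}$ with $P$ unramified.

\begin{lem}\label{lem:good}
Let $S$ be admissible and let $\cX$ be a model over $\cO_{k,S}$.
Suppose that $Y \to X$ extends to a finite \'etale morphism $\SL_{n, \cO_{k_0,S}} \to \cX$, and that the matrices occurring in $\Pi$ lie in $\SL_n(\cO_{k_0,S})$.
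Then, for $v \notin S$, a point of $X(L)$ is unramified if and only if its orbit contains a point of $\cX(\cO_L)$.
\end{lem}

\begin{proof}
Above a point of $\cX(\cO_L)$ the covering $Y \to X$ is unramified, which gives one implication.
Conversely, an unramified lift is a cocycle of $\Gal(L'/L)$ with values in $\SL_n(\cO_{L'})$, for some finite unramified extension $L'/L$ containing $k_0$.
By Lang's theorem and Hensel's lemma it has the form $h^{-1} \sigma(h)$ with $h \in \SL_n(\cO_{L'})$.
Then $h x_*$ is an integral point in the given orbit.
\end{proof}

\subsection{Realizing local cycles}

\begin{prop}\label{prop:real}
Let $S$ be admissible, and for $v \in S$ let $z_v$ be a zero-cycle of degree $d$ on $X_v$.
Suppose that $\sum_{v \in S} \langle \beta, z_v \rangle = 0$ for all $\ell \mid \# N$ and all $\beta \in H^2(E, \mu_{\ell^\infty})$.
Then there is a zero-cycle $z$ on $X$ such that
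\begin{itemize}
\item[(i)] $z \approx z_v$ on $X_v$ for every $v \in S$, and
\item[(ii)] on $X_v$, for every $v \notin S$, the cycle $z$ is $\approx$-equivalent to an unramified cycle.
\end{itemize}
\end{prop}

\begin{proof}
Call a family $(z_v)_{v \in S}$ realizable if such a $z$ exists.
The realizable families form a group.
So it is enough to show, for each prime $\ell$, that some prime-to-$\ell$ multiple of our family is realizable.

\emph{Step 1: Reduction to $\ell$-groups.}
Let $\Delta_1$ be an $\ell$-Sylow subgroup of $\Delta$, let $k_1 \subset k_0$ be its fixed field, and put $X_1 = Y/\Delta_1$.
This is a homogeneous space of $\SL_n$ over $k_1$ with stabilizer $N \cap \Delta_1$.
Its group $E_1$ is the preimage of $\Delta_1$ in $E$.
The map $f \colon X_1 \to X$ is equivariant, finite \'etale, and of degree prime to $\ell$.

The cycles $f^* z_v$ give zero-cycles on $X_1$ at all places of $k_1$ above $S$, all of the same degree.
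They satisfy the hypothesis for $E_1$, because $\langle \beta, f^* z_v \rangle = \langle \operatorname{cor} \beta, z_v \rangle$.
Moreover $f_*$ preserves $\approx$ and unramified cycles, and $f_* f^* = \deg f$.
It therefore suffices to realize the family on $X_1$.

Thus we may assume that $\Delta$ is an $\ell$-group.
If $N = 1$, then $X$ has a rational point $x$, there is only one orbit over each field, and $z = d \cdot x$ will do.
So let $q = \# N > 1$.
Since $\mu_\ell \subset k_0$ and $k_0/k$ is an $\ell$-extension, we have $\mu_\ell \subset k$.

\emph{Step 2: Reduction to effective cycles.}
The cycle $z_* = [x_*]_{k_0/k}$ is unramified outside $S$.
Its localizations are therefore realizable and satisfy the hypothesis.
Any $P \in X(L)$, with $L/k_v$ finite, lies in the orbit of $x_*$ over some finite extension $L'/L$ containing $k_0$.
Hence
\[
-[P]_{L/k_v} \approx ([L':L] - 1)\,[P]_{L/k_v} - [x_*]_{L'/k_v}.
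\]
After adding a large multiple of $z_*$ to all the $z_v$, we may thus assume that they are effective of degree $d > 0$.

\emph{Step 3: A point over an extension.}
Write $z_v = \sum_w [P_w]_{F_w/k_v}$, with fields $F_w$ and with repetitions allowed.
By Krasner's lemma and weak approximation, there is an extension $K/k$ of degree $d$ with $K \otimes_k k_v \simeq \prod_w F_w$ for $v \in S$, which is totally ramified at some place outside $S$.
The last condition makes $\varphi \colon G_K \to \Gamma = G_{k,S}$ surjective.
Let $\Sigma$ be the set of places above $S$, and put $\psi_w = \psi_{P_w}$.
In view of \eqref{eq:H3}, we are in the setting of \S \ref{ss:setting}, and our hypothesis is \eqref{eq:rec}.

Choose a modulus $\mathfrak{m}$ of $k_0$, supported at the finite places above $S$, such that every element $\equiv 1 \bmod \mathfrak{m}$ is a unit and a $q$-th power at each of these places.
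Choose a level $(V, m)$ such that $V$ fixes the ray class field of $k_0$ modulo $\mathfrak{m}$.
Theorem \ref{thm:scholz} gives a Scholz solution $\psi$ of this level, and hence a point $x \in X(K)$.
The cycle $[x]_{K/k}$ satisfies (i), and $x$ is unramified outside $\Sigma \cup Q$.

\emph{Step 4: Cancelling the places in $Q$.}
Fix $w \in Q$.
By (S3), $K_w$ contains the ray class field.
As $w$ has degree one, $K_w$ is the completion of $k_0$ at a prime $\mathfrak{p} = (\varpi)$ with $\varpi \equiv 1 \bmod \mathfrak{m}$.

Over $k_0$ we have $X = \SL_n/N$ with $N$ constant.
Identify $\mu_q$ with $\Z/q$ and map it to $N$ by $1 \mapsto \tau_w$.
For a field $F \supset k_0$ and $r \in F^\times$, the image of the Kummer class of $r$ in $H^1(F, N)$ defines an orbit $O(r) \subset X(F)$.
It contains $x_*$ if $r$ is a $q$-th power, and it is unramified at a place outside $S$ where $r$ is a unit.
By (S3), the point $x$ lies at $w$ in $O(\varpi^j u)$ for some $j \geq 1$ and some unit $u \in K_w^\times$.

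By strong approximation there is $t \in k_0$ that is close to $\varpi^j u + u^{-1}$ at $\mathfrak{p}$, close to $\varpi^j + 1$ at the finite places above $S$, and integral at all other finite places.
Put
\[
F = k_0[\xi]/(\xi^2 - t \xi + \varpi^j).
\]
At $\mathfrak{p}$ this algebra is split, and the two values of $\xi$ are close to $\varpi^j u$ and $u^{-1}$.
At the finite places above $S$ it is split too, with values close to $\varpi^j$ and $1$.
Hence $F$ is \'etale, and $\xi$ is a $q$-th power at all places above $S$ (the archimedean ones are complex).
Outside $S$, the element $\xi$ is a unit except at one place above $\mathfrak{p}$, where it is close to $\varpi^j u$.

Choose $x' \in X(F)$ lying in $O(\xi)$ over each factor of $F$, and put
\[
c_w = [x']_{F/k} - 2 z_*.
\]
Then $c_w \approx 0$ on $X_v$ for $v \in S$.
At the place $v$ below $w$, the cycle $c_w - [x]_{K_w/k_v}$ is $\approx$-equivalent to an unramified cycle.
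At all remaining places $c_w$ is unramified.
Therefore $z = [x]_{K/k} - \sum_{w \in Q} c_w$ satisfies (i) and (ii).
\end{proof}

\section{The moving lemma}\label{sec:move}

In this section $S$ is any finite set of places containing the archimedean ones, and $\cX$ is any model over $\cO_{k,S}$.
The cycle of Proposition \ref{prop:real} need not be integral, since its ramified parts only cancel each other.
We remove them by the following result.

\begin{prop}\label{prop:move}
Let $z$ be a zero-cycle on $X$.
Suppose that, for every $v \notin S$, it is $\approx$-equivalent on $X_v$ to an integral cycle.
Then $z \sim z'$ for some integral zero-cycle $z'$ on $X$.
\end{prop}

\subsection{Tools}

We need the following theorem of Rumely and Moret-Bailly.

\begin{thm}[{\cite[Th\'eor\`eme 1.3]{MB}}]\label{thm:MB}
Let $K$ be a number field, and let $\cZ$ be a model over $\cO_{K,S'}$ of a smooth geometrically integral variety $Z$.
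Then $Z$ has an integral closed point.
If $u \in S'$ is a finite place and $\Omega \subset Z(K_u)$ is open and nonempty, there are a finite extension $K'/K$ in which $u$ splits completely and a point of $\cZ(\cO_{K',S'})$ that lies in $\Omega$ at every place above $u$.
\end{thm}

We use it as follows.
Let $\cZ$ be a model over $\cO_{k,S}$, let $v \notin S$, let $L/k_v$ be finite, and let $P \in Z(L)$.
Choose $K/k$ with a place $u \mid v$ such that $K_u = L$, and let $S'$ consist of $u$ and the places above $S$.
We obtain:
\begin{itemize}
\item[($*$)]
There are a finite extension $K'/k$, a place $w \mid v$ with $K'_w = L$, and a point $x \in Z(K')$ that is arbitrarily close to $P$ at $w$.
If $P$ is integral, $x$ can be chosen integral.
\end{itemize}

Next let $\ol{C}$ be a family of smooth projective geometrically connected curves of genus $g$ over a base scheme.
Let $D \subset \ol{C}$ be a divisor that is finite \'etale of degree $e > 0$ over the base, and put $C = \ol{C} \setminus D$.
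The line bundles trivialized along $D$ are parametrized by a smooth group scheme $J = \coprod_d J^d$.
For $d \geq d_0 := 2g + e$, the natural map
\begin{equation}\label{eq:AJ}
\Sym^d C \to J^d
\end{equation}
is a bundle of affine spaces, and in particular smooth.
Its fibre over a trivialized line bundle is the space of sections that restrict to $1$ on $D$; see \cite[\S 3]{MB}.
Over a field, two divisors on $C$ with the same class in $J$ satisfy $z \sim z'$ \cite[Theorem 3.1]{SV}.

Finally, for $v \notin S$, integrality is an open condition on $(\Sym^d X)(k_v)$.
Indeed, let $L/k_v$ be a finite extension that splits all effective cycles of degree $d$.
Then $\cX(\cO_L)$ is open in $X(L)$, and the map $X(L)^d \to (\Sym^d X)(L)$ is proper.

\subsection{The case of curves}

\begin{lem}\label{lem:curve}
Let $C \subset X$ be a smooth geometrically connected closed curve containing an integral closed point $x_0$.
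Let $\ol{C}$ be its smooth completion and $D = \ol{C} \setminus C$.
Let $z$ be a divisor on $C$ whose class in $J(k_v)$ is that of an integral divisor for every $v \notin S$.
Then its class in $J(k)$ is that of an integral divisor.
\end{lem}

\begin{proof}
Note that $D \neq \emptyset$ since $X$ is affine.
The closure $\mathcal{C}$ of $C$ in $\cX$ is a model of $C$, because it contains the closure of $x_0$.
Choose a finite set $T$ of places outside $S$ such that, over $\cO_{k, S \cup T}$, the divisor $z$ is integral and $\mathcal{C}$ is the complement of a finite \'etale divisor in a smooth projective curve.

For $v \in T$, write the class of $z$ as that of $i_v^+ - i_v^-$, with $i_v^\pm$ effective and integral.
Let $M \geq d_0$.
By the smoothness of \eqref{eq:AJ}, the classes of effective integral divisors form a neighbourhood of the class of $M x_0$ in $J(k_v)$.

Apply ($*$) to $\mathcal{C}$ and to each point of each $i_v^-$, counted with multiplicity, and add up the push-forwards.
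We get an effective integral divisor $y$ on $C$ with the following property.
For $v \in T$, it is the sum of an effective integral divisor and of a divisor $j_v$ so close to $i_v^-$ that $M x_0 + j_v - i_v^-$ has the class of an effective integral divisor.
Hence $z_1 = z + y + M x_0$ has the class of an effective integral divisor at every $v \in T$.
Adding further copies of $x_0$, we may assume that $\deg z_1 \geq d_0$.

The fibre $\mathbb{A}$ of \eqref{eq:AJ} over the class of $z_1$ is an affine space over $k$.
For $v \in T$, the integral divisors form a nonempty open subset of $\mathbb{A}(k_v)$.
Moreover $\mathbb{A}$ extends to a bundle of affine spaces over $\cO_{k, S \cup T}$, whose $\cO_v$-points are integral divisors.
Since $S$ is nonempty, strong approximation gives an integral divisor $z_2 \in \mathbb{A}(k)$.
Then $z$ has the class of $z_2 - y - M x_0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:move}}

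The idea is to translate the points of $z$ onto a curve on which the local equivalences already hold.

\emph{Step 1: Rewriting the cycle.}
We claim that we can write
\[
z = \sum_{j=1}^r \varepsilon_j [x_j]_{K_j/k}, \qquad \varepsilon_j = \pm 1, \quad x_j \in X(K_j),
\]
and find, for all places $w$ of $K_j$ outside $S$, points $P_{j,w} \in \SL_n(K_{j,w})\, x_j$ such that
\begin{equation}\label{eq:bal}
\sum_j \varepsilon_j \sum_{w \mid v} [P_{j,w}]_{K_{j,w}/k_v} \ \text{ is integral for every } v \notin S.
\end{equation}

Start with the closed points of $z$, and with $P_{j,w} = x_j$.
There are only finitely many $v \notin S$ at which $z$ is not integral.
At each of them, it becomes integral after adding finitely many cycles $[gP]_{L/k_v} - [P]_{L/k_v}$.
For each such cycle, use ($*$) to find $x \in X(K')$ and a place $w \mid v$ with $K'_w = L$ at which $x$ lies in the orbit of $P$.
Add the two terms $[x]_{K'/k} - [x]_{K'/k}$ to the expression for $z$.
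At $w$, choose the point $gP$ for the first term and $P$ for the second; at every other place choose $x$ for both.
This proves the claim.

We add one more term, with $\varepsilon_0 = 0$: an integral closed point $x_0$ given by Theorem \ref{thm:MB}, with residue field $K_0$ and $P_{0,w} = x_0$.
Let $T$ be a nonempty finite set of places outside $S$ such that, over $\cO_{k, S \cup T}$, all the $x_j$ are integral and the action of $\SL_n$ extends to $\cX$.

\emph{Step 2: Local curves.}
Choose a smooth projective compactification $\ol{X}$ of $X$ whose boundary $\partial$ is a reduced divisor, and a projective embedding of $\ol{X}$.
Let $H$ be the vector space of $(\dim X - 1)$-tuples of forms of a fixed large degree.
Let $H^\circ \subset H$ be the open set of tuples that cut out a smooth curve $\ol{C} \subset \ol{X}$ meeting $\partial$ in an \'etale scheme $D$.
These curves are geometrically connected, so we have $J$ and \eqref{eq:AJ} over $H^\circ$.
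If the degree is large enough, the following hold.
\begin{itemize}
\item
Every reduced finite subscheme of degree at most $\sum_j [K_j : k]$ imposes independent conditions on the forms.
\item
For each $v \in T$, some $h_v \in H^\circ(k_v)$ defines a curve through all the $P_{j,w}$ with $w \mid v$.
This is Bertini's theorem in the form of \cite{KA}.
\end{itemize}

Let $I \subset \big( \prod_j \Res_{K_j/k} X \big) \times H^\circ$ be the scheme of pairs $((P_j), h)$ such that all the $P_j$ lie on the curve defined by $h$.
For $v \in T$, let $\Omega_v \subset I(k_v)$ be the set of pairs for which $P_0$ is integral and $\sum_j \varepsilon_j [P_j]$ has the class in $J$ of an integral divisor on that curve.
By \eqref{eq:bal}, it contains $b_v = ((P_{j,w}), h_v)$.

The set $\Omega_v$ is open.
Indeed, at a point of $\Omega_v$ write the class as $i^+ - i^-$, with $i^\pm$ effective and integral.
Adding a multiple of $[P_0]$ to both, we may assume that their degrees are at least $d_0$.
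Since $\Sym^{\deg i^-} C$ is smooth over $H^\circ$, the divisor $i^-$ deforms continuously to the nearby curves, and it stays integral.
Since \eqref{eq:AJ} is smooth, for nearby pairs the class of $\sum_j \varepsilon_j [P_j] + i^-$ is that of an effective divisor close to $i^+$, which is integral too.

Let $W \subset \prod_j \Res_{K_j/k} X$ be the open set of tuples that define a closed immersion $\coprod_j \Spec K_j \to X$.
Moving the $P_{j,w}$ slightly along the curve defined by $h_v$, we may assume that $b_v$ lies over $W$.
This keeps $b_v$ in $\Omega_v$, and it keeps each $P_{j,w}$ in its orbit.
Over $W$, the scheme $I$ is open in a vector bundle, by the independence of conditions.

\emph{Step 3: A global curve.}
Strong approximation holds for $\SL_n$ away from the archimedean places.
So there are $\gamma_j \in \SL_n(K_j)$, integral outside $S \cup T$, such that $x'_j = \gamma_j x_j$ is as close as we wish to $P_{j,w}$ at all places above $T$.
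Then $(x'_j) \in W(k)$.
By weak approximation in the fibre of the vector bundle over this point, there is $h \in H^\circ(k)$ with $((x'_j), h) \in \Omega_v$ for all $v \in T$.

Let $C \subset X$ be the curve defined by $h$.
It contains the point $x'_0$, which is integral, and the divisor $z_1 = \sum_j \varepsilon_j [x'_j]_{K_j/k}$.
This divisor is integral outside $S \cup T$, and at each $v \in T$ it has the class of an integral divisor.
By Lemma \ref{lem:curve}, we have $z_1 \sim z'$ with $z'$ integral.
Since $z \approx z_1$, the proposition follows. \qed

\section{Proofs of the main theorems}\label{sec:proofs}

It remains to put Propositions \ref{prop:real} and \ref{prop:move} together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose an admissible set $S' \supset S \cup T$ so large that Lemma \ref{lem:good} applies to $\cX$ over $\cO_{k,S'}$.
Let $E$ be the corresponding extension of $G_{k,S'}$.
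For $v \notin S'$ the cycle $z_v$ is integral, hence unramified.
So it pairs trivially with $H^2(E, \mu_{\ell^\infty})$ for $\ell \mid \# N$, because $H^2(\hat{\Z}, \mu_{\ell^\infty}) = 0$.
Therefore $(z_v)_{v \in S'}$ satisfies the hypothesis of Proposition \ref{prop:real}.
Let $z_1$ be the cycle that it provides.

At every $v \notin S$, the cycle $z_1$ is $\approx$-equivalent to an integral cycle.
For $v \in S' \setminus S$ this is $z_v$, and for $v \notin S'$ we use Lemma \ref{lem:good}.
By Proposition \ref{prop:move}, we have $z_1 \sim z$ with $z$ integral over $\cO_{k,S}$.
Then $z \sim z_v$ on $X_v$ for all $v \in S'$, and in particular $\deg z = d$.
\end{proof}

Corollary \ref{cor:index} follows by taking the residue fields of the points of an integral zero-cycle of degree one.

\begin{proof}[Proof of Theorem \ref{thm:emb}]
We may assume $N \neq 1$.
Choose an open normal subgroup $U \subset E$ with $U \cap N = 1$, whose image is $G_{k_0,S}$ for a totally imaginary field $k_0$ containing $\mu_{\# N}$.
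Embed $\Delta = E/U$ in $\SL_n(\Z)$ by even permutation matrices.
Let $\delta \in \Delta$ act on $\SL_{n, \cO_{k_0,S}}$ through the Galois action on $\cO_{k_0,S}$, combined with right translation by $\delta^{-1}$.
This action is free.
The quotient $\cX$ is therefore smooth and affine over $\cO_{k,S}$, and its generic fibre $X$ is a homogeneous space of $\SL_n$.

We have $X(\ol{k}) = \SL_n(\ol{k})/N$, and $\sigma \in G_k$ acts by $h \mapsto \sigma(h) \delta^{-1}$ for any $\delta \in \Delta$ above $\sigma|_{k_0}$.
Taking for $x_*$ the image of the identity, we see that the extension constructed in \S \ref{ss:points} is $E$, that $S$ is admissible, and that Lemma \ref{lem:good} applies.

The $\psi_v$ define points $z_v \in X(k_v)$ that satisfy the hypothesis of Proposition \ref{prop:real}.
That proposition, Lemma \ref{lem:good} and Proposition \ref{prop:move} give an integral zero-cycle of degree one.
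Its closed points are unramified outside $S$, so their residue fields $K_i$ carry the required lifts.
\end{proof}

\begin{rem}
A further example is constructed in \S 3 of the arXiv version of \cite{Dem}, as the quotient of a $\mathrm{PGL}_d$-torsor by the image of a $p$-group $H \subset \SL_d$.
By a corestriction argument it has no integral zero-cycle of degree prime to $p$.
This does not conflict with Corollary \ref{cor:index}.
The stabilizer in $\SL_d$ of that quotient is $\mu_d H$, rather than $H$ as stated there.
Its integral points are obstructed by a nonzero, locally trivial class in $H^2(\cO_{k,S}, \mu_d H/H)$, and by Poitou--Tate duality this is a Brauer--Manin obstruction.
The examples quoted in the introduction do not depend on this construction.
\end{rem}

\end{document}
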